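\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\rank}{\operatorname{rank}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\title{The Levi-flat Plateau problem for real-analytic boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M\subset\C^{n+1}$, $n\ge2$, be a compact real-analytic submanifold of
codimension two. We prove that $M$ bounds an immersed real-analytic Levi-flat
hypersurface outside a compact pluripolar set if and only if $M$ is nonminimal
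at its CR points, and that the hypersurface is unique. Nothing is assumed about
the CR singularities, the topology of $M$, or the CR orbits, which may be dense.
If the CR singularities are nondegenerate, the exceptional set is finite. We
also settle the case left open in the flattening theorem of Fang and Huang.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a compact submanifold $M$ of real codimension two in $\C^{n+1}$. The
\emph{Levi-flat Plateau problem} is the following question.

\medskip
\emph{Is $M$ the boundary of a real hypersurface foliated by complex
hypersurfaces?}
\medskip

Such a hypersurface is called Levi-flat. The question is the even-dimensional
counterpart of the complex Plateau problem solved by Harvey and
Lawson~\cite{HL}. For $n=1$ it goes back to Bishop~\cite{Bishop}; see
Bedford--Gaveau~\cite{BG} and Bedford--Klingenberg~\cite{BK}.

We take $n\ge2$, where there is a local obstruction. A point $p\in M$ is a
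\emph{CR singularity} if $T_pM$ is a complex hyperplane, and a \emph{CR point}
otherwise. We write $\Sigma$ for the set of CR singularities. At the CR points,
a boundary of a Levi-flat hypersurface must be \emph{nonminimal}: its local CR
orbits must have positive codimension in $M$.

Sufficient conditions have been found in two settings.
Dolbeault--Tomassini--Zaitsev~\cite{DTZ,DTZ2} treated smooth $M$ whose CR
singularities are elliptic and at least one in number. Such an $M$ is a sphere
with compact orbits, and they fill it in the sense of currents.
Fang--Huang--Yin--Zhou~\cite{FHYZ} obtained a nonsingular solution when $M$ has
exactly two CR singularities, both elliptic, and lies in the boundary of a
strongly pseudoconvex domain. In the second setting,
Lebl--Noell--Ravisankar~\cite{LNR} assume that $M=f(\partial\Omega)$, where
$\Omega\subset\C^n\times\R$ is a bounded domain whose boundary is real-analytic,
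connected, and has nondegenerate CR singularities, and $f$ is a real-analytic CR
embedding taking CR points to CR points. They extend $f$ to
$\overline\Omega$ as an immersion off the CR singularities. See also
Dolbeault~\cite{Dolbeault} and Henkin--Michel~\cite{HM}. In both settings the
orbits are compact and lie in level sets of a function on $M$. In general every
orbit may be dense (Example~\ref{ex:dense}), and then the Harvey--Lawson theorem
cannot be applied to them.

We show that for real-analytic $M$ nonminimality is the only obstruction, once
a small set of singularities is allowed. A \emph{sheet} is a nonsingular
real-analytic Levi-flat hypersurface; locally it is $\{\Im t=0\}$ for a
holomorphic submersion $t$. Let $W\subset\C^{n+1}$ be open. A closed subset
$H\subset W$ is a \emph{Levi-flat hypersurface with boundary $M$ in $W$} if its
germ at each $p\in W$ is a finite union of distinct germs of sheets, with one
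change when $p\in M$: one of these sheets contains $M$, and it is replaced by
one of the two closed halves into which $M$ divides it. Thus $H$ is properly
immersed in $W$, is real-analytic up to its boundary $M\cap W$, and is
nonsingular apart from self-intersections.

A \emph{solution} for $M$ is a pair $(H,Z)$, where $Z\subset\C^{n+1}$ is compact
and pluripolar and $H$ is a bounded Levi-flat hypersurface with boundary $M$ in
$\C^{n+1}\setminus Z$. The \emph{exceptional set} $Z$ has Hausdorff dimension at
most $2n$, while $H$ has dimension $2n+1$, and $Z\cap M$ is nowhere dense in
$M$.

\begin{thm}\label{thm:main}
Let $M\subset\C^{n+1}$, $n\ge2$, be a compact real-analytic submanifold of real
codimension two. A solution $(H,Z)$ for $M$ exists if and only if $M$ is
nonminimal at every CR point. Any two solutions agree outside the union of their
exceptional sets.

Moreover, the solution can be chosen so that the compact set $H\cup Z$ lies in
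the polynomial hull of $M$ and meets every closed curve that has odd linking
number with $M$.
\end{thm}

The dimension $2n$ of the exceptional set cannot be lowered
(Example~\ref{ex:cusp}). Large exceptional sets are caused only by the local
geometry of $M$. Call $p\in M$ \emph{flat} if $M$ lies in a sheet near $p$, that
is, if some holomorphic submersion near $p$ is real on $M$.

\begin{thm}\label{thm:finite}
Let $M$ be as in Theorem~\ref{thm:main}, and suppose every point of $M$ is flat.
Then there is a solution $(H,Z)$ with $Z$ finite.

If $n\ge3$, then $\overline H$ is locally a finite union of hypersurfaces
$\{\Im g=0\}$, with $g$ holomorphic and having at most an isolated critical
point, together with one half-sheet at the points of $M$. In particular
$\overline H$ is semianalytic and has finite volume.
\end{thm}

Isolated singular points do occur (Example~\ref{ex:cone}). The second assertion
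for $n=2$ would imply that $\C\mathbb{P}^2$ contains no compact real-analytic
Levi-flat hypersurface, which is a well-known open problem
(Example~\ref{ex:P2}).

Next we give a criterion for flatness. Near a CR singularity, choose coordinates
$(z,w)\in\C^n\times\C$ in which $M$ is
\begin{equation}\label{eq:graph}
w=\rho(z,\bar z),\qquad \rho=O(\|z\|^2),
\end{equation}
and let $A=\bigl(\rho_{z_j\bar z_k}(0)\bigr)$. As in~\cite{LNR}, the singularity
is \emph{$A$-nondegenerate} if $A$ is invertible. Building on work of
Huang--Yin~\cite{HY}, Fang--Huang~\cite{FH} proved that a nonminimal
real-analytic $M$ is flat at every $A$-nondegenerate singularity, except
possibly when $n=2$ and, in suitable coordinates,
\begin{equation}\label{eq:exceptional}
\rho=|z_1|^2-|z_2|^2+\lambda(z_1^2+\bar z_1^2+z_2^2+\bar z_2^2)+O(\|z\|^3),
\qquad \lambda\ge\tfrac12 .
\end{equation}
We remove this exception, and we allow degenerate $A$ when $n\ge4$.

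\begin{thm}\label{thm:flatten}
Let $M$ be a real-analytic germ of the form \eqref{eq:graph}, $n\ge2$, that is
nonminimal at its CR points. If $\rank A\ge\min(n,3)$, then $M$ is flat at the
origin.
\end{thm}

\begin{cor}\label{cor:nondeg}
Let $M$ be as in Theorem~\ref{thm:main} and nonminimal at its CR points.
\begin{enumerate}[(a)]
\item If every CR singularity is $A$-nondegenerate, then the conclusions of
Theorem~\ref{thm:finite} hold.
\item Suppose $M\subset\partial D$, where $D$ is a bounded strongly pseudoconvex
domain with $C^2$ boundary. Then there is a solution in which $Z$ is a finite
subset of $D$, $H\setminus M\subset D$, and $H$ has no self-intersections.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:main} covers $f(\partial\Omega)$ for every bounded
$\Omega\subset\C^n\times\R$ with real-analytic boundary and every real-analytic
CR embedding $f$, because the last coordinate of $\C^n\times\R$ gives a
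nonconstant real CR function on the image. The finer regularity statement
of~\cite[Theorem~1.1]{LNR} also has a counterpart in which the source need not
lie in $\C^n\times\R$.

\begin{thm}\label{thm:image}
Let $M$ be as in Corollary~\ref{cor:nondeg}(a). Let $f\colon M\to\C^{n+1}$ be a
real-analytic embedding that is CR at the CR points of $M$ and takes them to CR
points of $f(M)$. Then $f(M)$ has a solution whose exceptional set is the union
of $f(\Sigma)$ and a finite set.
\end{thm}

Two things are not proved here. Outside the case $n\ge3$ of
Theorem~\ref{thm:finite}, we do not show that $H$ has finite volume near $Z$, so
we do not claim that $M$ bounds $H$ in the sense of currents. Also, unlike
\cite{DTZ,FHYZ}, we say nothing about boundaries that are only smooth.

The proof does not fill the orbits one at a time. We extend the orbit foliation
to the envelope of holomorphy of a neighborhood of the flat points, and then
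select a hypersurface made of pieces of leaves, working inward from infinity and
counting modulo two. Several ingredients are borrowed. Extending a Levi
foliation over a Stein manifold is the method of Lins Neto~\cite{LN}. Sweeping
through level sets is familiar from proofs of the Hartogs theorem
(see~\cite{MP}), and working outside a polynomially convex set follows
Lupacciolu~\cite{Lupacciolu} and Chirka~\cite{Chirka}. The use of the
Diederich--Forn\ae ss theorem to control the orbits appears in Lebl~\cite{Lebl}.

The paper is arranged as follows. Section~\ref{sec:prelim} collects local
lemmas, and \S\ref{sec:examples} contains examples. The main construction is in
\S\ref{sec:filling}, and Theorem~\ref{thm:main} is deduced in \S\ref{sec:main}.
Theorem~\ref{thm:flatten} is proved in \S\ref{sec:flatten},
Theorem~\ref{thm:finite} and Corollary~\ref{cor:nondeg} in \S\ref{sec:finite},
and Theorem~\ref{thm:image} in \S\ref{sec:image}.

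\section{Preliminaries}\label{sec:prelim}

Except in \S\ref{sec:flatten}, $M$ is as in Theorem~\ref{thm:main}. The set
$\Sigma$ is real-analytic, and it is nowhere dense because no component of $M$
is a compact complex manifold. At a CR point $M$ is generic, that is, $T_pM$
spans $\C^{n+1}$ over $\C$. For standard facts on CR orbits see~\cite{BER}.

\begin{lemma}\label{lem:flat}
Suppose $M$ is nonminimal at its CR points.
\begin{enumerate}[(a)]
\item Every CR point is flat.
\item Let $t$ be a holomorphic submersion near $p\in M$ that is real on $M$.
The germs at $p$ of the foliation $\{t=\mathrm{const}\}$ and of the sheet
$H_p=\{\Im t=0\}$ do not depend on the choice of $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
An orbit of dimension $2n-2$ would be a complex manifold of positive dimension,
and a compact real-analytic subset of $\C^{n+1}$ contains none~\cite{DF}. Hence
all orbits in $M\setminus\Sigma$ have dimension $2n-1$. By the theorems of
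Nagano and Frobenius they form a real-analytic foliation. A local real first
integral with nonzero differential is a real-analytic CR function, so it extends
holomorphically. This proves (a).

Let $t$ and $t'$ be as in (b). They are constant on orbits, and the tangent
space of an orbit spans a complex hyperplane. So $dt\wedge dt'=0$ at the CR
points of $M$, and by genericity $dt\wedge dt'\equiv0$. Thus $t'=\kappa\circ t$
with $\kappa$ biholomorphic. As $t$ is nonconstant on $M$, the function $\kappa$
is real on an interval, and hence on the real axis near $t(p)$.
\end{proof}

We write $\widehat L$ for the polynomial hull of a compact set $L$. By
Josefson's theorem~\cite{Josefson}, a countable union of locally pluripolar sets
lies in $\{v=-\infty\}$ for some plurisubharmonic $v\not\equiv-\infty$ on
$\C^{n+1}$. Since the polynomial and plurisubharmonic hulls coincide, the hull
of a compact pluripolar set is pluripolar. A generic real-analytic submanifold
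is not pluripolar, since it contains a locally biholomorphic copy of a piece of
$\R^{n+1}$.

\begin{lemma}\label{lem:polar}
A real-analytic submanifold of $\C^{n+1}$ that is nowhere generic is pluripolar.
In particular, $\Sigma$ and $\widehat\Sigma$ are pluripolar.
\end{lemma}

\begin{proof}
Complexify a local parametrization. The resulting holomorphic map has rank at
most $n$ at real points, hence everywhere. Its image therefore lies in a
countable union of complex submanifolds of dimension at most $n$. The set
$\Sigma$ is a countable union of real-analytic submanifolds, whose tangent
spaces lie in the complex hyperplanes $T_pM$.
\end{proof}

A \emph{cycle} in an open set is a closed subset that is locally a finite union
of sheets. By analyticity, two sheets with distinct germs at a point have
distinct germs at all nearby points. We can therefore \emph{add} cycles modulo
two: at each point, keep the germs of sheets that occur an odd number of times.
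When $M$ is nonminimal we include the halves of $H_p$, with the rule that the
two halves add up to $H_p$. Then the sum of two Levi-flat hypersurfaces with
boundary $M$ is a cycle, and adding a cycle to such a hypersurface gives another
one.

The hypothesis $n\ge2$ enters the construction through the next two lemmas.

\begin{lemma}\label{lem:min}
If $\varphi_1,\varphi_2$ are smooth and strictly plurisubharmonic near
$0\in\C^n$, $n\ge2$, then $\min(\varphi_1,\varphi_2)$ has no local maximum at
$0$.
\end{lemma}

\begin{proof}
The only case not covered by the maximum principle is
$\varphi_1(0)=\varphi_2(0)$, and we may take this value to be $0$. By Taylor's
formula, $\varphi_1\ge\Re h+c\|z\|^2$ near $0$, with $c>0$ and $h$ a holomorphic
polynomial vanishing at $0$. The set $\{h=0\}$ contains a complex curve through
$0$. On this curve $\varphi_1>0$ except at $0$, and $\varphi_2$ takes positive
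values arbitrarily close to $0$.
\end{proof}

\begin{lemma}\label{lem:box}
Let $\varphi(z,t)$ be smooth and strictly plurisubharmonic near
$0\in\C^n\times\C$, $n\ge2$, with $\varphi(0)=0$. There are arbitrarily small
neighborhoods $B$ of $0$ with the following properties. Put $\Delta=t(B)$ and
$V=B\cap\{\varphi>0\}$. Then $\{z_0\}\times\Delta\subset V$ for some $z_0$, and
the slices $B\cap\{t=c\}$ and $V\cap\{t=c\}$ are connected for every
$c\in\Delta$.
\end{lemma}

\begin{proof}
Suppose $\varphi(\cdot,0)$ is not critical at $0$. Use $\varphi$, $t$, and
$2n-1$ of the real coordinates of $z$ as smooth coordinates, and let $B$ be a
product of an interval, a disc, and a ball. Choose $(z_0,0)\in V$ and shrink the
disc.

Otherwise let $Q$ be the real Hessian of $\varphi(\cdot,0)$ at $0$. Since
$Q(v)+Q(iv)>0$ for $v\ne0$, a real subspace on which $Q\le0$ has dimension at
most $n$. So $Q$ is positive definite on a real two-plane. Write
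$z=(x,y)\in\R^2\times\R^{2n-2}$ accordingly, and let
$B=\{|x|<r,\ |y|<r',\ |t|<r'\}$. For small $r$ and $r'\ll r$, the function
$\varphi$ is convex in $x$ on $B$ and positive on $B\cap\{|x|>r/2\}$. By
convexity, every point of $V$ is joined to the latter set by a segment in $V$ on
which $(y,t)$ is constant. The slices of $B\cap\{|x|>r/2\}$ are connected, and
the lemma follows.
\end{proof}

\section{Examples}\label{sec:examples}

The first example lies outside both settings described in the introduction.

\begin{example}\label{ex:dense}
Let $\lambda_0,\dots,\lambda_n\in\R$ be linearly independent over $\mathbb Q$,
and let
\[
M=\Bigl\{z\in(\C^*)^{n+1}:\ \sum\lambda_j\log|z_j|=0,\ \
\sum(\log|z_j|)^2=1\Bigr\}.
\]
This is a product of an $(n-1)$-sphere and a torus, and it has no CR
singularities. The orbits are the leaves of $\sum\lambda_j\,d\arg z_j=0$, and
they are dense. Hence every continuous real CR function on $M$ is constant. The
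solution is obtained by replacing the second equation with an inequality.
\end{example}

Isolated singular points cannot be avoided, even when $M$ lies in a sphere.

\begin{example}\label{ex:cone}
The set $M=\{\Im(z_0^2+\dots+z_n^2)=0,\ \|z\|=1\}$ is diffeomorphic to
$S^n\times S^n$. Its CR singularities are its real and its purely imaginary
points. It bounds $\{\Im\sum z_j^2=0,\ \|z\|\le1\}$, so by uniqueness every
exceptional set contains the origin.
\end{example}

The next example combines two examples from~\cite[\S3]{LNR}.

\begin{example}\label{ex:cusp}
For $0<\epsilon<1$, the map $(z,s)\mapsto(z,s^2+is^3)$ embeds the sphere
$\|z\|^2+(s+\epsilon)^2=1$ of $\C^n\times\R$ in $\C^{n+1}$. The image of the
closed ball is a solution outside $Z=\{(z,0):\|z\|^2\le1-\epsilon^2\}$, and it
has a cusp along $Z$. By uniqueness every exceptional set contains $Z$, which
has dimension $2n$.
\end{example}

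The last example explains the restriction $n\ge3$ in Theorem~\ref{thm:finite}.

\begin{example}\label{ex:P2}
Suppose $\C\mathbb P^2$ contained a compact real-analytic Levi-flat hypersurface
(see~\cite{Shafikov} for this problem). Its preimage $M$ in the unit sphere of
$\C^3$ would be nonminimal, without CR singularities, and would bound the cone
over $M$. Near the vertex this cone is not a finite union of hypersurfaces
$\{\Im g=0\}$. Indeed, it is a union of complex discs through $0$, which would
force $g=g(0)$ on an open piece of a real hypersurface.
\end{example}

\section{Filling along the leaves}\label{sec:filling}

Assume that $M$ is nonminimal at its CR points. Let $E$ be the set of points of
$M$ that are not flat, and put $M'=M\setminus E$. By Lemma~\ref{lem:flat}, $E$
is a compact subset of $\Sigma$.

We will use twice that a section of a sheaf over a subset of a metrizable space
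extends to a neighborhood of that subset~\cite[II.3.3]{Godement}. First, the
germs in Lemma~\ref{lem:flat}(b) define a nonsingular holomorphic foliation on a
neighborhood $U$ of $M'$, which we may take as small as we like.

Let $\pi\colon X\to\C^{n+1}$ be the disjoint union of the envelopes of
holomorphy of the components of $U$. Then $X$ is a Stein manifold, $\pi$ is
locally biholomorphic, and we regard $U$, and with it $M'$, as a subset of $X$.
Every meromorphic function on $U$ extends meromorphically to $X$~\cite{KS}.
Apply this to the slopes of the tangent hyperplanes of the leaves. Integrability
persists by the identity theorem, so we obtain a holomorphic foliation $\sF$ of
codimension one on $X$. Its singular set $S$ is analytic of codimension at least
two and does not meet $U$. A \emph{flow box} is a chart $(z,t)$ on
$X\setminus S$ in which $\sF$ is $\{t=\mathrm{const}\}$; the slices are called
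\emph{plaques}.

Fix a smooth strictly plurisubharmonic exhaustion $\chi$ of $X$. For an open set
$D\Subset X$, choose $a_1,\dots,a_m\in\mathcal O(X)$ whose common zero set near
$\overline D$ is $S$, and put
\[
\psi=\chi+\log\sum|a_j|^2-C,
\]
with $C$ so large that $\psi\le-1$ on $D$. We call $\psi$ a \emph{barrier} on
$D$. It is smooth and strictly plurisubharmonic on $D\setminus S$ and tends to
$-\infty$ at $S$.

An \emph{$\sF$-cycle} is a cycle in an open subset of $X\setminus S$ whose
sheets are unions of plaques. In a flow box such a sheet is $\{t\in\gamma\}$ for
a nonsingular real-analytic arc $\gamma$. A \emph{filling} of an open set
$W\subset X\setminus S$ is a Levi-flat hypersurface with boundary $M'$ in $W$
whose full sheets are of this form. The sum of two fillings is an $\sF$-cycle.
A filling contains the germ of the plaque through each of its points outside
$M'$.

\begin{lemma}\label{lem:nocycle}
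Let $u_1,u_2$ be smooth plurisubharmonic functions on $X$. An $\sF$-cycle $T$ in
$\{u_1>0,\,u_2>0\}\setminus S$ that is relatively compact in $X$ is empty.
\end{lemma}

\begin{proof}
Let $\psi$ be a barrier on a neighborhood of $\overline T$. If $T\neq\emptyset$,
then for small $\delta>0$ the function $\min(u_1+\delta\psi,u_2+\delta\psi)$ is
positive somewhere on $T$. The part of $T$ where it is nonnegative is compact,
so it attains a maximum on $T$. This contradicts Lemma~\ref{lem:min}, applied in
the plaque through the maximum point.
\end{proof}

\begin{prop}\label{prop:fill}
Let $P$ be a polynomial with $|P|<1$ on $E$. Then
$W_P=\{|P\circ\pi|>1\}\setminus S$ has a filling that is relatively compact in
$X$.
\end{prop}

\begin{proof}
Put $u=|P\circ\pi|^2-1$. The set $M'\cap\{u\ge0\}$ is compact; choose $R$ such
that $\chi<R$ on it. Let $\psi$ be a barrier on $D=\{\chi<R+2\}$. For
$\delta>0$ define $\varphi_\delta=u+\delta\psi$ and
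\[
W_\delta=\{x\in D\setminus S:\varphi_\delta>0\},\qquad
C_\delta=\{x\in D\setminus S:\varphi_\delta\ge0,\ \chi\le R+1\}.
\]
The set $C_\delta$ is compact, and $u\ge\delta$ wherever $\varphi_\delta\ge0$.
As $\delta$ decreases to $0$, the sets $W_\delta$ increase to $W_P\cap D$. Call
$\delta$ \emph{good} if $W_\delta$ has a filling $H_\delta$ contained in
$\{\chi\le R+1\}$.

\emph{Step 1: such a filling lies in $\{\chi\le R\}$ and is unique.}
If the first claim failed, $\min(\varphi_\delta,\chi-R)$ would attain a positive
maximum on $H_\delta$, by compactness of $C_\delta$. The maximum point is not in
$M'$, so its plaque lies in $H_\delta$ near it. This contradicts
Lemma~\ref{lem:min}. The sum of two such fillings is an $\sF$-cycle, and if it
were nonempty $\varphi_\delta$ would attain a maximum on it, which is again
impossible.

Large $\delta$ are good because $W_\delta$ is empty. If $\delta$ is good, so is
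every larger number, and the fillings are compatible by uniqueness. Suppose the
infimum of the good numbers is positive, and call it $\delta$. Since
$W_\delta=\bigcup_{\delta'>\delta}W_{\delta'}$, it is good. We will find a
smaller good number.

\emph{Step 2: local extension.}
Let $q\in D\setminus S$ with $\varphi_\delta(q)=0$. In a flow box at $q$, take a
small $B\subset W_P\cap D$ as in Lemma~\ref{lem:box}, so that
$V=B\cap W_\delta$. Let $H^+$ be a half of $H_q$ if $q\in M'$, and let
$H^+=\emptyset$ otherwise. For small $B$ this is a filling of $B$. So
$T=H_\delta+H^+$ is an $\sF$-cycle in $V$. It meets each slice of $V$ in an open
and closed subset, and the slices are connected. Hence
\[
T=V\cap\{t\in\Gamma\},\qquad \Gamma=\{c\in\Delta:(z_0,c)\in T\}.
\]
The set $\Gamma$ is closed in $\Delta$ and is locally a finite union of
nonsingular real-analytic arcs. Therefore $(B\cap\{t\in\Gamma\})+H^+$ is a
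filling of $B$ that extends $H_\delta\cap B$. It is the only one: an $\sF$-cycle
in $B$ that misses $V$ is empty, since every slice of $B$ is connected and meets
$V$.

As $B$ can be arbitrarily small, there is exactly one germ of a filling at $q$
that agrees with $H_\delta$ on $W_\delta$. If $\chi(q)>R$, this germ is empty by
Step~1.

\emph{Step 3: global extension.}
By their uniqueness, these germs and the germs of $H_\delta$ form a section of
the sheaf of fillings over $G=\{x\in D\setminus S:\varphi_\delta\ge0\}$. Extend
it to a filling $H'$ of an open neighborhood $O$ of $G$. Then $H'$ misses
$G\cap\{\chi>R\}$. The compact sets $C_{\delta'}$ decrease to
$C_\delta\subset G$ as $\delta'$ increases to $\delta$. So for some
$\delta'<\delta$ we have
\[
C_{\delta'}\subset O,\qquad
H'\cap C_{\delta'}\subset\{\chi<R+\tfrac12\}.
\]
Then $H'\cap W_{\delta'}\cap\{\chi\le R+1\}$ is a filling of $W_{\delta'}$, and
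$\delta'$ is good. This is a contradiction.

Thus every $\delta>0$ is good. The union of the $H_\delta$ is a filling of
$W_P\cap D$ contained in $\{\chi\le R\}$, and so it is also a filling of $W_P$.
\end{proof}

\section{Existence and uniqueness}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Necessity.} Let $(H,Z)$ be a solution. The CR points outside $Z$ are dense
in $M$. Near each of them some holomorphic submersion is real on $M$, and its
restriction to $M$ is a real CR function with nonzero differential. So $M$ is
nonminimal at these points. Minimality is an open condition for real-analytic CR
manifolds, so $M$ is nonminimal at every CR point.

\emph{Uniqueness.} Let $(H_1,Z_1)$ and $(H_2,Z_2)$ be solutions. Then
$T=H_1+H_2$ is a bounded cycle in the complement of $Z_1\cup Z_2$. Choose a
plurisubharmonic $v\not\equiv-\infty$ that is $-\infty$ on $Z_1\cup Z_2$. If
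$T\ne\emptyset$, then $v$ is finite somewhere on $T$, as a real hypersurface is
not pluripolar. So $v+\|z\|^2$ attains its maximum over $\overline T$ at a point
of $T$. A germ of a complex hypersurface in $T$ passes through that point,
contradicting the maximum principle.

\emph{Existence.} We use the notation of \S\ref{sec:filling}. By
Lemma~\ref{lem:nocycle}, the fillings given by Proposition~\ref{prop:fill} for
two polynomials agree where both are defined. The sets $\{|P|>1\}$ with $|P|<1$
on $E$ cover $\C^{n+1}\setminus\widehat E$. So the fillings glue to a filling of
$X\setminus(S\cup\pi^{-1}(\widehat E))$. Let $K$ be its closure in
$X\setminus\pi^{-1}(\widehat E)$.

The map $\pi\colon K\to\C^{n+1}\setminus\widehat E$ is proper, because a compact
subset of the target is covered by finitely many of the sets $\{|P|>1\}$. If
$|P|<1$ on all of $M$, then the filling of $W_P$ is an $\sF$-cycle, and it is
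empty by Lemma~\ref{lem:nocycle}. Hence $\pi(K)\subset\widehat M$. It follows
that $\widehat E\cup\pi(K\cap S)$ is a compact subset of $\widehat M$. It is
pluripolar, by Lemma~\ref{lem:polar} and because $\pi(S)$ is a countable union
of complex submanifolds of positive codimension. Let $Z$ be its polynomial hull,
which is again a compact pluripolar subset of $\widehat M$.

A point $p\notin Z$ has finitely many preimages in $K$, and none of them is in
$S$. Exactly one of them lies on $M'\subset X$ if $p\in M$, and none does
otherwise. By properness, over a small neighborhood of $p$ the set $K$ consists
of small representatives of its germs at these preimages. Define $H$ near $p$ to
be the sum modulo two of their images under $\pi$. These local definitions
agree, and $(H,Z)$ is a solution with $H\cup Z\subset\widehat M$.

\emph{Linking.} The complement of the polynomially convex set $Z$ is simply
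connected~\cite{Forstneric}. A closed curve that misses $H\cup Z$ therefore
bounds a singular disc in $\C^{n+1}\setminus Z$. Separating the sheets exhibits
$H$ as the image of a proper immersion of a manifold with boundary
$M\setminus Z$. After a small perturbation, the disc is smooth and transverse to
this immersion and to its boundary. Their fiber product is then a compact
one-manifold whose boundary points are the intersections of the disc with $M$.
The number of these points is even.
\end{proof}

\section{Flattening at CR singularities}\label{sec:flatten}

We use the following consequence of~\cite[Theorem~1.1]{Severi}.
\begin{equation}\label{eq:severi}
\parbox{0.82\textwidth}{\emph{If $M$ is given by \eqref{eq:graph} and
$\rank A\ge2$, then every real-analytic function on $M$ that is CR at the CR
points extends holomorphically to a neighborhood of the origin.}}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:flatten}]
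By the theorem of Fang--Huang stated in the introduction, it is enough to treat
two cases: $\rank A\ge3$, and \eqref{eq:exceptional}.

Parametrize $M$ by $z$ and complexify, writing $\zeta$ for $\bar z$. All
functions are germs at $0\in\C^{2n}$. Put
$h^*(z,\zeta)=\overline{h(\bar\zeta,\bar z)}$, $\sigma=\rho^*$, and
$\Pi(z,\zeta)=(z,\rho(z,\zeta))$. The partial differentials $d_z\sigma$ and
$d_\zeta\rho$ vanish on sets of codimension at least $\rank A\ge2$. At CR points
the $(1,0)$ and $(0,1)$ vectors are spanned by the fields
\[
L'=\sigma_{z_k}\partial_{z_j}-\sigma_{z_j}\partial_{z_k},\qquad
L''=\rho_{\zeta_m}\partial_{\zeta_l}-\rho_{\zeta_l}\partial_{\zeta_m}.
\]
We write $\rho_{z\zeta}$ and $\sigma_{z\zeta}$ for the mixed Hessians, viewed as
bilinear forms in a $z$-vector and a $\zeta$-vector.

\emph{Step 1: the orbit foliation.}
For some pair $L',L''$ we have $\rho_{z\zeta}(L',L'')\not\equiv0$. If
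$\rank A\ge3$, this is because a bilinear form that vanishes on a product of two
hyperplanes has rank at most two. In case \eqref{eq:exceptional}, the quadratic
part of this function is
$(2\lambda z_2-\zeta_2)(2\lambda\zeta_2-z_2)-(2\lambda z_1+\zeta_1)(2\lambda\zeta_1+z_1)$.
Now
\[
d_\zeta\rho([L',L''])=-\rho_{z\zeta}(L',L''),\qquad
d_z\sigma([L',L''])=\sigma_{z\zeta}(L',L'').
\]
So the form
$\rho_{z\zeta}(L',L'')\,d_z\sigma+\sigma_{z\zeta}(L',L'')\,d_\zeta\rho$
annihilates the $(1,0)$ vectors, the $(0,1)$ vectors, and $[L',L'']$. On an open
subset of $M$ these span a hyperplane, which by nonminimality is the
complexified tangent space of the orbit. Cancel common factors to get
\[
\omega=\alpha\,d_z\sigma+\beta\,d_\zeta\rho,\qquad
\alpha,\beta\text{ relatively prime},\quad\alpha\not\equiv0 .
\]
By the identity theorem $\omega\wedge d\omega=0$ and $\omega\wedge\omega^*=0$.
The second equation says $\alpha\alpha^*=\beta\beta^*$, so $\beta^*$ is a unit
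times $\alpha$. Write
\[
\theta=\omega/\beta=d\rho-\sum p_j\,dz_j,\qquad
p_j=\rho_{z_j}-(\alpha/\beta)\sigma_{z_j}.
\]
Contracting $\theta\wedge d\theta=0$ with any of the fields $L''$ gives
$\theta\wedge\sum(L''p_j)\,dz_j=0$. The terms containing $d\zeta$ show that
$L''p_j=0$.

\emph{Step 2: if $\beta$ is a unit, then $M$ is flat.}
In this case the $p_j$ are real-analytic CR functions on $M$, so
$p_j=\tilde p_j\circ\Pi$ with $\tilde p_j$ holomorphic, by \eqref{eq:severi}.
Since $\Pi$ is generically a submersion, $dw-\sum\tilde p_j\,dz_j$ is
integrable. Let $f$ be a first integral with $f(0)=0$ and $df(0)\ne0$, and put
$g=f\circ\Pi$. Both $dg$ and $dg^*$ are proportional to $\omega$. So $g^*$ is
CR, and $g^*=k\circ\Pi$ for a holomorphic $k$ with $dk\wedge df=0$. Hence
$k=\kappa\circ f$, that is, $\bar f=\kappa(f)$ on $M$. The function
$cf+\bar c\,\kappa(f)$ is real on $M$, and it is a submersion for $c=1$ or for
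$c=i$.

\emph{Step 3: $\beta$ is a unit if $\rank A\ge3$.}
Otherwise $\alpha(0)=0$. Choose a point near $0$ at which $\alpha=0$,
$\beta\ne0$, and $d_\zeta\rho\ne0$. There $\omega\neq0$, so $d\omega$ vanishes
on $\ker\omega$. For a $z$-vector $v'\in\ker d_z\sigma$ and a $\zeta$-vector
$v''\in\ker d_\zeta\rho$ this gives
\[
0=d\omega(v',v'')=\beta\rho_{z\zeta}(v',v'')-\alpha\sigma_{z\zeta}(v',v'')
=\beta\rho_{z\zeta}(v',v'').
\]
So $\rho_{z\zeta}$ has rank at most two at that point, a contradiction.

\emph{Step 4: $\beta$ is a unit in case \eqref{eq:exceptional}.}
Here $n=2$ and $\rho_{\zeta\zeta}(0)$ is invertible. By the Morse lemma with
parameters there are coordinates $(z,x,y)$ with $\rho=c(z)+xy$. The fibers of
$\Pi$ are curves, and $L''$ is a multiple of $x\partial_x-y\partial_y$. The
meromorphic function $p_j$ is invariant under the flow of this field. So
$p_j(z,x,y)=p_j(z,x_0,xy/x_0)$ for a generic small $x_0\ne0$, first near
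$(0,x_0,0)$ and then near $0$ by continuation. Thus $p_j=\tilde p_j\circ\Pi$
with $\tilde p_j$ meromorphic. Clear denominators in
$dw-\sum\tilde p_j\,dz_j$ to get
\[
\eta=b\,dw+a_1\,dz_1+a_2\,dz_2,
\]
whose zero set $\Gamma$ has dimension at most one. The forms $\Pi^*\eta$ and
$\omega$ are proportional and vanish only in codimension at least two, so they
differ by a unit. We may assume they are equal. Then
\[
b\circ\Pi=\beta,\qquad a_j\circ\Pi=\alpha\sigma_{z_j}-\beta\rho_{z_j}.
\]

Suppose $\beta(0)=0$. Then $N=\{\alpha=\beta=0\}$ has dimension two, and
$N\subset\Pi^{-1}(\Gamma)$. So $\Gamma$ contains an irreducible curve
$\Gamma_1$, parametrized by $\tau\mapsto(z(\tau),w(\tau))$ with
$(z(0),w(0))=0$. Also, the projection of $N$ to the $z$-space lies in a curve.
Since $N$ is invariant under $(z,\zeta)\mapsto(\bar\zeta,\bar z)$, its
projection to the $\zeta$-space lies in a curve too, which we call $\Lambda$.

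The set $\Pi^{-1}(\Gamma_1)$ has pure dimension two, and on it $\beta=0$ and
$\alpha\,d_z\sigma=0$. As $A$ is invertible, $\{d_z\sigma=0\}$ is a graph over
the $z$-space, so it is not a component of $\Pi^{-1}(\Gamma_1)$. Therefore
$\Pi^{-1}(\Gamma_1)\subset N$, which means that
\begin{equation}\label{eq:fixedcurve}
\{\zeta:\rho(z(\tau),\zeta)=w(\tau)\}\subset\Lambda
\quad\text{for all small }\tau .
\end{equation}
For $\tau=0$ the left side consists of two smooth transverse branches
$\Lambda_1,\Lambda_2$. Take a point of $\Lambda_i\setminus\{0\}$ near which
$\Lambda=\Lambda_i$. For small $\tau$, the left side of \eqref{eq:fixedcurve}
contains a piece of a curve close to that point, and this piece lies in
$\Lambda_i$. So $\rho(z(\tau),\cdot)=w(\tau)$ on all of
$\Lambda_1\cup\Lambda_2$. Hence $d_\zeta\rho(z(\tau),0)=0$ and
$w(\tau)=\rho(z(\tau),0)$. As $A$ is invertible, $z(\tau)=0$ and then
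$w(\tau)=0$ for all small $\tau$, which is absurd.
\end{proof}

\section{Regularity when the boundary is flat}\label{sec:finite}

Assume that every point of $M$ is flat. Then $M$ is nonminimal at its CR points
and $E=\emptyset$, so we may take $P=2$ in Proposition~\ref{prop:fill}. The set
$K\subset X$ of \S\ref{sec:main} is compact and is the closure of the filling
$K\setminus S$. We regard $M$ as a subset of $X$; it does not meet $S$. Let
$\psi$ be a barrier on a neighborhood of $K$. Our goal is to show that $K\cap S$
is finite.

\begin{lemma}\label{lem:big}
The set $K$ meets no irreducible component of $S$ of dimension at least two.
\end{lemma}

\begin{proof}
We double the variables, as in the theory of viscosity solutions. Let $S_1$ be
such a component, and let $q$ maximize $\chi$ on $S_1\cap K$. Take coordinates
centered at $q$ and a small closed ball $B$ that misses $M$. For small $c>0$ the
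function $\varphi(x)=\chi(x)-c\|x\|^2$ is strictly plurisubharmonic on $B$.
Choose $m<\varphi(q)$ with $\varphi<m$ on $S_1\cap K\cap\partial B$. On
$(S_1\cap B)\times(K\cap B)$ consider
\[
\Phi(x,y)=\varphi(x)-\tau\|x-y\|^2+\epsilon\psi(y).
\]
By compactness we can fix $\tau$ so large that $\Phi\le m$, for all
$\epsilon>0$, whenever $x$ or $y$ is in $\partial B$. Since $q$ is a limit of
points of $K\setminus S$, we have $\Phi(q,y)>m$ for some $y$ and some small
$\epsilon$. So $\Phi$ has a maximum at a point $(x_0,y_0)$ with $x_0,y_0$
interior to $B$ and $y_0\notin S$.

The plaque through $y_0$ lies in $K$. Its translate by $x_0-y_0$ meets $S_1$ in
an analytic set of positive dimension at $x_0$. On this set the strictly
plurisubharmonic function $x\mapsto\Phi(x,x-x_0+y_0)$ has a local maximum, which
is impossible.
\end{proof}

\begin{lemma}\label{lem:small}
Let $q\in K\cap S$ with $\dim_qS\le n-2$. Near $q$, the set $K$ contains $S$ and
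is a finite union of hypersurfaces $\{\Im g=0\}$, where each $g$ is holomorphic
with critical set $S$.
\end{lemma}

\begin{proof}
Malgrange~\cite{Malgrange} proved that an integrable holomorphic one-form whose
zeros have codimension at least three is locally a unit times an exact form. So
$\sF$ has a first integral $g$ near $q$ with $g(q)=0$ and critical set $S$, and
$g=0$ on $S$ near $q$. Let $B$ be a small ball about $q$ that misses $M$, and
let $\Delta$ be a much smaller disc about $0$. For $c\in\Delta$ the set
$B\cap g^{-1}(c)\setminus S$ is connected. For $c\ne0$ this follows from the
Kato--Matsumoto theorem~\cite{KM} that the Milnor fiber is
$(n-1-\dim_qS)$-connected. For $c=0$ it holds because the hypersurface
$g^{-1}(0)$ is regular in codimension one, hence normal and locally irreducible.

Each of these sets is therefore contained in $K$ or disjoint from it. Looking at
$K$ in a flow box at a regular point of $B\cap g^{-1}(0)$, and shrinking
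$\Delta$, we find that $K\setminus S=g^{-1}(\Gamma)\setminus S$ in
$B\cap g^{-1}(\Delta)$, where $\Gamma$ is a finite union of nonsingular
real-analytic arcs through $0$. As $q\in K$, the set $\Gamma$ is nonempty. Take
closures, and straighten each arc by a change of coordinate in $\Delta$.
\end{proof}

For $n=2$ we need Cano's reduction of singularities~\cite{Cano} (see
also~\cite{CC}). Near any point of a threefold, a holomorphic foliation of
codimension one is transformed by finitely many blow-ups with smooth centers
into a foliation with only simple singularities. We use just one property of the
result: at all singular points except isolated ones, it is locally the product
of a singular foliation of a surface and a disc.

\begin{lemma}\label{lem:curve}
If $n=2$ and $C$ is an irreducible curve in $S$, then $K\cap C$ is finite.
\end{lemma}

\begin{proof}
We claim that each $q_0\in C$ has a punctured neighborhood in $C$ in which
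$K\cap C$ is open. Granting this, the points of $K\cap C$ that are not interior
in $C$ form a finite set. Its complement in $C$ is connected and meets $K$ in an
open and closed subset. As $X$ is Stein, $C$ is not compact, so that subset is
empty and the lemma follows.

Let $\mu\colon Y\to W$ be a reduction of singularities near $q_0$, and let
$\sF'$ be the transformed foliation. If $q\in C\setminus\{q_0\}$ is close enough
to $q_0$, then properness of $\mu$ gives the following.
\begin{enumerate}[(i)]
\item Near $q$, the set $S$ is the smooth curve $C$, and $\mu$ is biholomorphic
over the complement of $C$.
\item The fiber $\mu^{-1}(q)$ has dimension at most one. It contains no curve of
singular points of $\sF'$, and $\sF'$ is a product at each singular point in it.
\item Near this fiber, either $\mu$ is biholomorphic or $\mu^{-1}(C)$ is a
hypersurface.
\end{enumerate}
Suppose such a $q$ lies in $K$ but is not interior to $K\cap C$. Work near $q$,
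and let $K'$ be the closure of $\mu^{-1}(K\setminus C)$. The set
$K'\cap\mu^{-1}(q)$ is nonempty. At regular points of $\sF'$, the set $K'$ is a
union of plaques, because a hypersurface does not disconnect a plaque. At a
product point it is invariant under translation along the disc factor.

The set $K'\cap\mu^{-1}(C)$ contains no irreducible analytic germ at a point of
$\mu^{-1}(q)$ on which $\mu$ is nonconstant, since its image would be a
neighborhood of $q$ in $C$. By (ii) it follows that $K'\cap\mu^{-1}(q)$ consists
of regular points of $\sF'$. So $\mu$ is not biholomorphic there, and
$\mu^{-1}(C)$ is a hypersurface. It also follows that the plaque through any
point of $K'\cap\mu^{-1}(q)$ meets $\mu^{-1}(C)$, near that point, in a curve
contained in $\mu^{-1}(q)$. An irreducible component of $\mu^{-1}(q)$ containing
a branch of this curve is tangent to $\sF'$. It meets $K'$ in an open and closed
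subset, so it lies in $K'$ and in a single leaf.

Thus some leaf meets $\mu^{-1}(q)$ in a compact curve, and a small neighborhood
$V'$ of this curve in the leaf meets $\mu^{-1}(C)$ nowhere else. By Remmert's
theorem $V=\mu(V')$ is an analytic surface near $q$. It satisfies
$V\cap C=\{q\}$, and $V\setminus\{q\}$ is smooth and tangent to $\sF$.

Let $f$ be a reduced equation of $V$, and let $\omega$ be a one-form defining
$\sF$ with zero set $C$. At the points of $V\setminus\{q\}$ we have
$\omega=h\,df$ with $h$ holomorphic and nowhere zero. The surface $V$ is normal,
so $h$ and $1/h$ extend across $q$. Hence $\omega=h\,df+f\eta$ near $q$, with
$h(q)\ne0$ and $\eta$ a holomorphic one-form. Along $C$, where $\omega=0$, the
function $f$ satisfies the linear differential equation $df=-f\eta/h$, and
$f(q)=0$. So $f=0$ on $C$, contradicting $V\cap C=\{q\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
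If $n=2$, the compact set $K$ meets only finitely many irreducible components of
$S$, and $K\cap S$ is finite by Lemma~\ref{lem:curve}. If $n\ge3$, then
$\dim_qS\le1\le n-2$ at each $q\in K\cap S$ by Lemma~\ref{lem:big}. By
Lemma~\ref{lem:small}, $K\cap S$ is open in $S$. It is then a compact analytic
subset of a Stein manifold, so it consists of finitely many isolated points of
$S$. In both cases the exceptional set constructed in \S\ref{sec:main} is the
finite set $\pi(K\cap S)$.

For $n\ge3$, Lemma~\ref{lem:small} shows that $\overline H$ is locally a sum
modulo two of sets of the stated form. If $g(q)=0$ and $q$ is an isolated
critical point of $g$, then $\{\Im g=0\}\setminus\{q\}$ is connected near $q$,
because its link is the union of two closed pages of the Milnor fibration. So
two such germs either coincide or have nowhere dense intersection, and the sum
is the union of those that occur an odd number of times.
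\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nondeg}]
Part (a) follows from Lemma~\ref{lem:flat} and Theorems~\ref{thm:flatten}
and~\ref{thm:finite}.

For (b), let $r$ be a strictly plurisubharmonic defining function of $D$ near
$\overline D$. At a CR singularity, $T_pM$ is the complex tangent space of
$\partial D$. In coordinates \eqref{eq:graph} we may assume the linear part of
$r$ is $-\Re w$. The mixed quadratic terms of $r(z,\rho)=0$ show that the
Hermitian part of $A$ is the Levi form of $r$. So $A$ is invertible and (a)
applies.

Choose $U$ inside a pseudoconvex domain $\{r<\epsilon_0\}$; then $\pi(X)$ lies
in that domain as well. Suppose $r\circ\pi$ attained its maximum over $K$ at a
point $q\notin M$. In coordinates centered at $q$, and for
$0<\epsilon\ll c\ll1$, the strictly plurisubharmonic function
$r\circ\pi-c\|x\|^2+\epsilon\psi$ would have a local maximum on $K$ at a point
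outside $S\cup M$. This is impossible. Hence $\pi(K\setminus M)\subset D$, and
so $Z\subset D$ and $H\setminus M\subset D$. No full sheet of $H$ passes through
a point of $\partial D$, as $r$ would have a maximum on one of its leaves.

Let $T$ be the set of self-intersection points of $H$. It is bounded, closed in
$\C^{n+1}\setminus Z$, and disjoint from $M$. Two complex hypersurfaces through
a point meet in dimension at least $n-1\ge1$, so every point of $T$ lies on a
complex curve in $T$. If $T$ were nonempty,
$\|z\|^2+\sum_{q\in Z}\log\|z-q\|$ would attain a maximum on it, contradicting
the maximum principle.
\end{proof}

\section{CR images}\label{sec:image}

\begin{proof}[Proof of Theorem~\ref{thm:image}]
By \eqref{eq:severi}, $f$ extends holomorphically near the CR singularities, and
hence to a neighborhood of $M$. Choose $U$ within this neighborhood. Then $f$
extends to a holomorphic map $F\colon X\to\C^{n+1}$. Let $J$ be its Jacobian
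determinant, and keep the notation of \S\ref{sec:finite}. At a CR point of $M$
the image of $dF$ contains the tangent space of the generic manifold $f(M)$, so
$J\neq0$ on $M\setminus\Sigma$. We show that $J\ne0$ on
$K\setminus(S\cup\Sigma)$, adapting the argument of~\cite[\S4]{LNR} to
noncompact leaves.

For $x\in K\setminus S$, take a small flow box with $t(x)=0$. We may assume that
$\Sigma\subset\{t=0\}$ in it: if $x\in\Sigma$, take $t$ real on $M$, so that
$\Sigma$ is the critical set of $t|_M$. Let $T$ be the set of those $x$ that are
limits of points $x_k\in K$ with $J(x_k)=0$ and $t(x_k)\ne0$. It is closed in
$K\setminus S$. If it is nonempty, let $x$ maximize $\psi$ on $T$.

The analytic set $\{J=0,\ t=t(x_k)\}$ has positive dimension at each of its
points and misses $M$. So its component through $x_k$ lies in $K$. Apply the
maximum principle on this component to $\psi(y)-c\|y-x_k\|^2$, with small fixed
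$c,r>0$. It gives a point $y_k$ of the component with
\[
\|y_k-x_k\|=r,\qquad \psi(y_k)\ge\psi(x_k)+cr^2 .
\]
A limit point of the $y_k$ belongs to $T$ and has a larger value of $\psi$ than
$x$. Therefore $T=\emptyset$.

Now suppose $J(x)=0$ at some $x\in K\setminus(S\cup M)$. Other plaques in $K$
accumulate on the plaque through $x$. Since $T=\emptyset$, Hurwitz's theorem
shows that $J$ vanishes identically on the plaque through $x$. Let $T'$ be the
closure in $K\setminus S$ of the set of such points. As $T=\emptyset$, each
point of $T'$ is a limit of such points in its own plaque $L$. So $J=0$ on $L$,
and $L\cap M\subset\Sigma$. By~\cite[Proposition~2.1]{LNR},
$\dim\Sigma\le n\le2n-2$, so $L\setminus M$ is connected and hence contained in
$K$. Thus $T'$ is a union of plaques on which $\psi$ attains a maximum, a
contradiction.

Put $Z=f(\Sigma)\cup F(K\cap S)$. This compact set is pluripolar by
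Lemma~\ref{lem:polar}, since $\dim f(\Sigma)\le n$ and $K\cap S$ is finite. Over
$\C^{n+1}\setminus Z$, the map $F$ is proper on $K$ and locally biholomorphic at
the points of $K$, and each point of $f(M)$ has exactly one preimage on $M$.
Projecting $K$ modulo two as in \S\ref{sec:main}, with $F$ in place of $\pi$,
gives a solution for $f(M)$ with exceptional set $Z$.
\end{proof}

\end{document}
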